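\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{corone}{Corollary 1}
\newtheorem*{cortwo}{Corollary 2}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{nrmk}[thm]{Remark}
\newtheorem*{exone}{Example 1}
\newtheorem*{conv}{Conventions}

\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\fr}{fr}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\dcl}{dcl}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\gen}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\title[Complements of subpfaffian sets]{Complements of subpfaffian sets over an arbitrary o-minimal structure}
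\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 03C64, 58A17; Secondary 12H05}
\keywords{O-minimal structures, Rolle leaves, model completeness}

\begin{document}

\begin{abstract}
Let $\R$ be any o-minimal expansion of the real field. We show that the projections of finite unions of intersections of definable sets and Rolle leaves of definable $1$-forms make up a class closed under complements. Thus the first stage $\R_1$ of the pfaffian closure $\PP(\R)$ is already model complete. It follows that Lion and Speissegger's theorem of the complement for nested subpfaffian sets holds without their hypothesis of analytic cell decomposition. We also deduce that, over the real field, no finite stage of the construction of $\PP(\R)$ exhausts it.
\end{abstract}

\maketitle

\section*{Introduction}

This paper is about the sets that can be described, using existential quantifiers only, in terms of non-spiralling solutions of Pfaff equations. The finiteness theorems of Khovanskii \cite{Kho} and of Moussu and Roche \cite{MR} control the number of components of such sets, but they say nothing about complements. For pfaffian functions restricted to compact boxes, complements were handled by Wilkie \cite{Wil96} and Gabrielov \cite{Gab}. In the unrestricted case, Wilkie \cite{Wil99}, Lion and Rolin \cite{LR} and Speissegger \cite{Spe} proved o-minimality by admitting further operations, namely closures or Hausdorff limits.

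Lion and Speissegger \cite{LS} then obtained a theorem of the complement without these operations. They allow \emph{nested} leaves, that is, leaves of equations posed on earlier leaves, and they require the underlying o-minimal structure to have analytic cell decomposition. We show that neither the nesting nor the analyticity is needed. We begin with the definitions.

Let $\omega$ be a nonsingular (that is, nowhere vanishing) $1$-form on a manifold $M$. A \textbf{Rolle leaf} of $\omega$ is a connected hypersurface $L$, closed in $M$, such that $T_aL=\ker\omega(a)$ for all $a\in L$ and such that every $C^1$-curve in $M$ with both endpoints in $L$ is tangent to $\ker\omega$ somewhere. Since only $\ker\omega$ matters, the definition also applies to fields of hyperplanes.

Fix an o-minimal expansion $\R$ of the real field. A \textbf{Rolle hypersurface over $\R$} is a Rolle leaf of a nonsingular $1$-form of class $C^1$ on some $\RR^n$ whose coefficients are definable in $\R$. Let $\R_1$ be the expansion of $\R$ by all Rolle hypersurfaces over $\R$, and put $\R_0:=\R$ and $\R_{j+1}:=(\R_j)_1$. The union of this tower is the \textbf{pfaffian closure} $\PP(\R)$, which is o-minimal by \cite{Spe}.

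\begin{exone}
Let $f$ be a $C^1$-function on an open interval $J$, definable in $\R$. The graph of a primitive of $f$ is a Rolle leaf of $dy-f\,dx$ on $J\times\RR$, and $J\times\RR$ is semialgebraically diffeomorphic to $\RR^2$. So the primitive is definable in $\R_1$. In particular, $\R_1$ defines the logarithm.
\end{exone}

A \textbf{pfaffian set over $\R$} is a finite union of sets $A\cap L_1\cap\dots\cap L_k$, where $k\ge0$, the set $A\subseteq\RR^n$ is definable in $\R$ and the $L_j\subseteq\RR^n$ are Rolle hypersurfaces over $\R$. Its coordinate projections are called \textbf{subpfaffian over $\R$}.

\begin{mainthm}
For every o-minimal expansion $\R$ of the real field, the class of subpfaffian sets over $\R$ is closed under complements. Hence it is the class of all sets definable in $\R_1$, and $\R_1$ is model complete in the language of all $\R$-definable sets and all Rolle hypersurfaces over $\R$.
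\end{mainthm}

The model completeness of $\R_1$ is recorded as unknown in \cite{Notes}. To compare the Main Theorem with \cite{LS}, let $M$ be a $C^2$-manifold and $TM=d_0\supseteq\dots\supseteq d_k$ be $C^1$-distributions on $M$, all definable in $\R$, with $d_j$ of codimension $j$. If $V_0=M$ and each $V_j$, for $j\ge1$, is a Rolle leaf of the restriction of $d_j$ to $V_{j-1}$, we call $V_k$ a \textbf{nested Rolle leaf over $\R$}. A \textbf{nested subpfaffian set over $\R$} is a projection of a finite union of sets $A\cap V$, with $A$ definable in $\R$ and $V$ such a leaf. Applying the Main Theorem to each $\R_j$ in turn gives:

\begin{corone}
For every o-minimal expansion $\R$ of the real field, the sets definable in $\PP(\R)$ are exactly the nested subpfaffian sets over $\R$. In particular, the latter are closed under complements, and $\PP(\R)$ is model complete in the language of nested Rolle leaves over $\R$.
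\end{corone}

For $\R$ with analytic cell decomposition this is the main result of \cite{LS}, where the general case is posed as an open problem. The Main Theorem gives more than \cite{LS} even for the real field, because nested subpfaffian sets need not be subpfaffian:

\begin{cortwo}
Let $\R$ be the real field. Then for every $j$, some function definable in $\R_{j+1}$ is not definable in $\R_j$. For instance, no restriction of the dilogarithm to an open subinterval of $(0,1)$ is definable in $\R_1$.
\end{cortwo}

Our results concern leaves. We do not decide whether the real field with the functions of unrestricted pfaffian chains is model complete in the language of these functions; see \cite{LS,Vor} for that question. Differential-algebraic obstructions to membership in a pfaffian chain, related in spirit to Corollary 2, are given in \cite{FJN}.

As in \cite{Gab,LS}, the problem comes down to a statement about frontiers.

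\begin{thmone}
The frontier of a nonempty subpfaffian set $Z$ over $\R$ is contained in a subpfaffian set over $\R$ of dimension less than $\dim Z$.
\end{thmone}

The frontier of a single leaf of an analytic $1$-form was studied by Cano, Lion and Moussu \cite{CLM}. For an intersection of leaves of forms $\omega_1,\dots,\omega_k$, the equations of the frontier arise as limits of linear combinations of the $\omega_j$. Such a combination is in general not integrable, and the analysis in \cite{LS} produces a nested system. Analyticity is used there to recover the Rolle property inside leaves that are not definable in $\R$.

Our main point, Proposition \ref{key}, is that the space of limit equations always has a basis of \emph{individually integrable} forms. To prove this, we differentiate a combination of the $\omega_j$ in the direction in which the limit is taken. This removes every term whose logarithmic derivative is not integrable at infinity, without changing the limit. The terms that remain are comparable in size, so Gaussian elimination can be carried out with bounded coefficients. The Rolle property is then needed only for one definable form on a definable open set, where no analyticity is required.

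Several ingredients come from elsewhere. Shortening a linear relation by differentiating it goes back to Ostrowski \cite{Ost} and, for differential forms, to Ax \cite{Ax}. We work at generic points, where limits are residues in the sense of Van den Dries and Lewenberg \cite{DL}, and with derivations obeying the chain rule for definable functions, as in \cite{FK}. Proposition \ref{haefliger} is a generic form of the definable Haefliger theorem of Lion and Speissegger \cite{LSH}, and the fiber cutting in Section \ref{khov} follows \cite{MR,Spe,LS}; we include proofs of both. Section \ref{fields} translates subpfaffian sets into differential algebra, and Section \ref{residues} contains the main argument. Theorem 1 and the Main Theorem are proved in Section \ref{limits}, and the corollaries in Section \ref{conclusion}.

\begin{conv}
We write $\PP$ for $\PP(\R)$. ``Definable'' refers to $\R$ and ``$\PP$-definable'' to $\PP$, always with real parameters, and we usually omit ``over $\R$''. Manifolds are embedded and of class at least $C^1$. A $1$-form $\omega$ is \textbf{integrable} if $\omega\wedge d\omega=0$. We put $\fr S:=\cl S\setminus S$ and $\bd S:=\cl S\setminus\operatorname{int}S$. The fiber of $S$ over $z$ is $S_z$, and $\Pi_e$ is the projection on the first $e$ coordinates.

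We use the basic theory of o-minimal structures \cite{vdD,DM} for both $\R$ and $\PP$. This includes $C^p$-cell decomposition for finite $p$, Whitney stratification, Sard's theorem, and the inequality $\dim\fr S<\dim S$ for nonempty $S$.

If $L$ is a Rolle hypersurface, then so are $L\times\RR$ and the images of $L$ under permutations of coordinates. Hence subpfaffian sets are closed under finite unions, products and intersections, and under images and preimages by definable maps.
\end{conv}

\section{Preliminaries}\label{prelim}

In this section we collect what we need about the Rolle property.

\begin{lemma}\label{pullback}
Let $L$ be a Rolle leaf of a nonsingular $C^1$-form $\omega$ on an open set $U\subseteq\RR^n$. Let $N$ be a connected manifold and $f:N\to U$ a $C^1$-map.
\begin{enumerate}
\item If $f^*\omega=0$, then $f^{-1}(L)$ is empty or equal to $N$.
\item If $f^*\omega$ is nonsingular, then each component of $f^{-1}(L)$ is a Rolle leaf of $f^*\omega$. There are finitely many components if $L$ and $f$ are $\PP$-definable.
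\item The form $\omega\wedge d\omega$ vanishes at every point of $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near a point of $L$ and in suitable linear coordinates, $\omega$ is a multiple of $dy-\sum g_i(x,y)dx_i$ with $g_i$ of class $C^1$, and $L$ is the graph of a function $h$ with $\partial h/\partial x_i=g_i(x,h)$. If a curve $(x(s),y(s))$ starts on $L$ and is tangent to $\ker\omega$, then $y(s)$ and $h(x(s))$ solve the same initial value problem, so they agree. In case (1), the closed set $f^{-1}(L)$ is therefore also open. The equations for $h$ show that $L$ is of class $C^2$. So $d\omega$ restricts to zero on $L$, which gives (3).

In case (2), $f$ is transverse to $L$, and it maps curves with endpoints in $f^{-1}(L)$ to curves with endpoints in $L$. Finiteness follows from the o-minimality of $\PP$.
\end{proof}

\begin{df}
Let $\omega$ be a $C^1$-form, possibly with zeros, on an open set $V\subseteq\RR^n$. A \textbf{level function} of $\omega$ is a continuous real function that is constant along each $C^1$-curve $\gamma$ with $\omega(\gamma')=0$ throughout, and strictly increasing along each $C^1$-curve with $\omega(\gamma')>0$ throughout. We call $\omega$ \textbf{ordered on $V$} if it has a level function on some neighbourhood of each compact subset of $V$.
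\end{df}

\begin{lemma}\label{ordered}
If $\omega$ is nonsingular, integrable and ordered on $V$, then every leaf of the foliation it defines on $V$ is a Rolle leaf.
\end{lemma}

\begin{proof}
Suppose a curve nowhere tangent to $\ker\omega$ has both endpoints on a leaf $L$, and join these endpoints by a second curve inside $L$. A level function defined near both curves is strictly monotone on the first and constant on the second, which is absurd. In particular, $L$ meets each flow box in at most one plaque, so it is embedded and closed in $V$.
\end{proof}

\begin{prop}[compare \cite{LSH}]\label{haefliger}
Let $(\omega_p)$ be a definable family of integrable $C^1$-forms on open sets $U_p\subseteq\RR^n$. There is a definable family of closed, nowhere dense sets $Z_p\subseteq\RR^n$ such that $\omega_p$ is ordered on $U_p\setminus Z_p$.
\end{prop}

\begin{proof}
We use induction on $n$, with nothing to prove for $n=0$. The sets removed below are given by cell decomposition or by explicit formulas. They are therefore uniform in $p$, which we suppress.

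Decompose $U$ into $C^2$-cells on which the coefficients of $\omega$ have constant sign. We discard the cells that are not open and treat the others separately. After a definable $C^2$-diffeomorphism of the form $(x,y)\mapsto(\psi(x),\chi(x,y))$, we may assume that $U=\RR^{n-1}\times\RR$ and that the coefficient $a$ of $dy$ is identically zero or everywhere positive. We may also assume that $\omega$ is nonsingular, since the zero form is ordered.

Let $\omega^c$ be the pull-back of $\omega$ by $x\mapsto(x,c)$. By induction, there is a definable family of closed, nowhere dense sets $Z^c\subseteq\RR^{n-1}$ off which $\omega^c$ is ordered. We include in $Z^c$ the boundary of the zero set of $\omega^c$.

If $a=0$, integrability gives $\omega\wedge\partial\omega/\partial y=0$. Then $\omega(x,y)$ is a positive multiple of $\omega^0(x)$, and $Z^0\times\RR$ is as required.

Assume that $a>0$. Let $Z'$ be the set of limits of sequences $x_\nu\in Z^{c_\nu}\cup Z^{-c_\nu}$ with $c_\nu\to+\infty$. Then $Z'\times\{0\}$ lies in the frontier of $\{(x,1/c):c>0,\ x\in Z^c\cup Z^{-c}\}$, so $\dim Z'<n-1$. It suffices to show that $\omega$ is ordered on $C\times\RR$ for each open cell $C$ disjoint from $Z'$.

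A compact subset of $C\times\RR$ lies in some $B\times(-c,c)$, where $B$ is open, connected, simply connected and relatively compact in $C$. For large $c$, the set $\cl B$ misses $Z^c\cup Z^{-c}$. Then each of the forms $\omega^{\pm c}$ is zero or nonsingular on $B$ and has a level function $\phi_\pm$ on $B$.

We extend the foliation of $B\times(-c,c)$ to a topological foliation of $B\times\RR$. It is given locally by the level sets of continuous functions $J$ that are strictly increasing in $y$. Below, $G$ denotes a local $C^1$-function whose differential is a positive multiple of $\omega$, as provided by Frobenius's theorem.
\begin{itemize}
\item Where $|y|<c$, take $J:=G$.
\item Where $\pm y>c$, take $J:=y+\phi_\pm(x)$.
\item Near a point with $y=c$ we have $\phi_+(x)=\theta(G(x,c))$ for some continuous, strictly increasing $\theta$. Indeed, either $G(\cdot,c)$ is a submersion defining the same oriented foliation as $\omega^c$, or both $G(\cdot,c)$ and $\phi_+$ are constant. Take $J:=\theta\circ G$ for $y\le c$ and $J:=y-c+\phi_+(x)$ for $y\ge c$. Points with $y=-c$ are treated in the same way.
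\end{itemize}
On overlaps, these functions differ locally by increasing homeomorphisms, and their level sets are locally graphs of continuous functions of $x$.

The lift to a leaf of a compact path in $B$ stays bounded, because $y+\phi_\pm(x)$ is constant along it while $\pm y\ge c$. So every path lifts completely, from any initial point. Since $B$ is simply connected, every leaf is the graph of a continuous function on $B$. Fix $x_0\in B$ and let $\phi(x,y)$ be the height over $x_0$ of the leaf through $(x,y)$. Locally, $\phi$ is the composition of $J$ with an increasing homeomorphism. Hence $\phi$ is a level function of $\omega$ on $B\times(-c,c)$.
\end{proof}

\section{Khovanskii theory}\label{khov}

Let $L_1,\dots,L_k\subseteq\RR^m$ be Rolle hypersurfaces with forms $\omega_1,\dots,\omega_k$. If some fixed subfamily of the $\omega_j$ is at every point a basis of their span, we call $X:=\RR^m\cap L_1\cap\dots\cap L_k$ a \textbf{pfaffian manifold}. The leaves in that subfamily meet transversally, and by Lemma \ref{pullback}(1) the set $X$ is a union of components of their intersection. So $X$ is a closed submanifold of $\RR^m$ with $T_aX=\bigcap_j\ker\omega_j(a)$.

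\begin{lemma}\label{cutting}
Let $Y\subseteq\RR^n$ be subpfaffian and $e\le n$. There are finitely many pfaffian manifolds $X_i\subseteq\RR^{m_i}$ and definable $C^1$-maps $g_i:\RR^{m_i}\to\RR^n$ such that
\begin{enumerate}
\item $g_i(X_i)\subseteq Y$, and $\Pi_e\circ g_i$ is an immersion on $X_i$;
\item for $z\in\RR^e$, each component of $Y\cap\Pi_e^{-1}(z)$ meets $\bigcup_ig_i(X_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The conclusion passes to finite unions. So let $Y=g(A\cap L_1\cap\dots\cap L_k)$ with $A$ and $g$ definable; we use induction on $\dim A$. Partition $A$ into definable $C^2$-cells on each of which $g$ is $C^2$ and the restriction of every subfamily of
\[
\omega_1,\dots,\omega_k,\ g^*dz_1,\dots,g^*dz_e
\]
has constant rank. (Cell decomposition achieves this on the cells of top dimension, and one repeats the process on the others.) Each cell is definably $C^2$-diffeomorphic to some $\RR^m$ with $m\le\dim A$.

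By Lemma \ref{pullback}, we may thus assume that $Y=g(X)$, where $X\subseteq\RR^m$ is a pfaffian manifold, $g$ is $C^1$ on $\RR^m$, and
\[
E(u):=\ker d(\Pi_e\circ g)(u)\cap\bigcap_j\ker\omega_j(u)
\]
has the same dimension for all $u\in\RR^m$. If this dimension is $0$, we are done.

Otherwise $\{(u,p):u-p\perp E(u)\}$ has dimension less than $2m$. So for some $p\in\RR^m$, the definable set $B:=\{u:u-p\perp E(u)\}$ has dimension less than $m$. The fibers of $\Pi_e\circ g$ on $X$ are closed submanifolds of $\RR^m$ with tangent spaces $E(u)$. Each of their components has a point nearest to $p$, and this point lies in $B$. Hence each component of a fiber of $Y$ contains a component of a fiber of $g(B\cap X)$, and we apply the inductive hypothesis to the latter set.
\end{proof}

Taking $e=n$, we obtain:

\begin{cor}\label{charts}
Every subpfaffian set is a finite union of sets $g(X)$, where $X\subseteq\RR^m$ is a pfaffian manifold and $g$ is a definable $C^1$-map on $\RR^m$ whose restriction to $X$ is an immersion. \qed
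\end{cor}

\section{Split fields}\label{fields}

Our aim here is to recognize the generic points of subpfaffian sets by differential algebra. We fix a sufficiently saturated elementary extension $\MM$ of $\PP$ and write $S^*$ for the extension to $\MM$ of a $\PP$-definable set $S$. For a finite tuple $a$ from $\MM$, put
\[
\gen a:=\{f(a):f\text{ definable}\},\qquad \dcl(a):=\{f(a):f\ \PP\text{-definable}\}.
\]
A tuple in $\MM^e$ is \textbf{generic} if it lies in no $S^*$ with $S\subseteq\RR^e$ a $\PP$-definable set of dimension less than $e$. It is \textbf{free} if this holds for all definable $S$.

A $\PP$-definable condition satisfied by a generic tuple $x$ holds on some open $\PP$-definable cell $D$ with $x\in D^*$; we say that it holds \textbf{around $x$}. The same applies to definable conditions, free tuples and definable cells. In particular, each function under consideration is $C^p$ around the relevant tuple, for any given finite $p$.

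Every field $F=\gen a$ is generated by a free tuple $c$, called a \textbf{basis}, and it is the field of germs of definable functions around $c$. The germs of definable $1$-forms around $c$ make up the $F$-vector space
\[
\Omega_F:=\bigoplus_iF\,dc_i,
\]
and the exterior algebra $\bigwedge\Omega_F$ carries the usual operator $d$. By the chain rule, these objects do not depend on $c$, and the $da_i$ span $\Omega_F$. Every free tuple in $F$ extends to a basis. So a tuple in $F$ is free if and only if its differentials are linearly independent, and an inclusion $F\subseteq F'$ of such fields induces an embedding of exterior algebras that commutes with $d$.

Now let $x\in\MM^e$ be generic. Then $\dcl(x)$ is the field of germs of $\PP$-definable functions around $x$, with commuting derivations $\partial_1,\dots,\partial_e$. A \textbf{field over $x$} is a field $F=\gen a\subseteq\dcl(x)$ that contains the entries of $x$. For $\eta=\sum f_l\,dg_l\in\Omega_F$, put
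\[
\eta(\partial_i):=\sum f_l\,\partial_ig_l\in\dcl(x).
\]
This is well defined: if $c=\alpha(x)$ is a basis of $F$, it is the $i$-th coefficient of $\alpha^*\eta$. We call $\eta$ a \textbf{relation} if $\eta(\partial_i)=0$ for all $i$.

\begin{df}
A field $F$ over $x$ is \textbf{split} if $\Omega_F$ is spanned by $dx_1,\dots,dx_e$ together with integrable relations.
\end{df}

\begin{nrmk}\label{splitrmk}
Let $F$ be split over $x$. Since $dx_i(\partial_j)=\delta_{ij}$, the space of relations is complementary to the span of the $dx_i$ and has a basis of integrable forms. For $f\in F$, the coefficient of $dx_i$ in the resulting decomposition of $df$ is $\partial_if$, so $F$ is closed under each $\partial_i$. If $F_0$ is split over a subtuple of $x$, then $\gen{F,F_0}$ is split over $x$, because its $1$-forms are spanned by $\Omega_F$ and $\Omega_{F_0}$.
\end{nrmk}

\begin{prop}\label{dictionary}
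Let $x\in\MM^e$ be generic and $b\in\MM^r$. The following are equivalent:
\begin{enumerate}
\item $(x,b)\in Y^*$ for some subpfaffian set $Y$ with $\dim Y\le e$;
\item $b$ lies in a split field over $x$;
\item $b$ lies in a field $F$ over $x$ such that each $db_l$ is an $F$-linear combination of $dx_1,\dots,dx_e$ and integrable relations.
\end{enumerate}
\end{prop}

\begin{proof}
(1)$\Rightarrow$(2). By Corollary \ref{charts}, we have $(x,b)=g(a)$ with $a\in X^*$, where $X=\bigcap L_j\subseteq\RR^m$ is a pfaffian manifold of dimension at most $e$, with forms $\omega_j$. Put $h:=\Pi_e\circ g$. Being generic, $x$ is not a critical value of $h$ on $X^*$. So $dh(a)$ is bijective on the tangent space at $a$, and $a$ is isolated in its fiber. Hence $F:=\gen a$ is a field over $x$, and it contains $b$.

Write $a=\psi(c)$, with $c=\alpha(x)$ a basis of $F$ and $\psi$ definable. The covectors $\omega_j(a)$ and $dh_i(a)$ have entries in $F$ and together have rank $m$. So the forms $\psi^*\omega_j$ and $dx_i$ span $\Omega_F$. Each $\psi^*\omega_j$ is a relation, since $\psi\circ\alpha$ takes values in $L_j$ around $x$.

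If $\psi^*\omega_j\ne0$, then it is $C^1$ and nonsingular on an open cell around $c$. By Lemma \ref{pullback}(2) and (3), the form $\psi^*\omega_j\wedge d\psi^*\omega_j$ vanishes at the points of this cell that $\psi$ maps into $L_j$. Hence it vanishes at $c$, which means that it is zero in $\bigwedge\Omega_F$.

(2)$\Rightarrow$(3) is clear.

(3)$\Rightarrow$(1). Let $c=\alpha(x)\in\MM^m$ be a basis of $F$, and write $(x,b)=g(c)$ with $g$ definable. Choose linearly independent integrable relations $\omega_1,\dots,\omega_k$ that witness (3). On some open $C^2$-cell $U$ around $c$, the map $g$ and the $\omega_j$ are $C^1$, the $\omega_j$ are integrable and pointwise independent, and $dg$ has rank at most $e$ on $\bigcap_j\ker\omega_j$.

Since $c$ is free, Proposition \ref{haefliger} allows us to shrink $U$ so that each $\omega_j$ is ordered on $U$. After changing the basis by a definable $C^2$-diffeomorphism, we have $U=\RR^m$. By Lemma \ref{ordered}, all leaves of the $\omega_j$ are now Rolle hypersurfaces.

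Let $D$ be an open cell around $x$ on which $\alpha$ is $C^1$ and all $\alpha^*\omega_j$ vanish. By Lemma \ref{pullback}(1), the set $\alpha(D)$ lies in a single leaf $L_j$ of $\omega_j$. The map $g$ has rank at most $e$ on the manifold $X:=\bigcap L_j$, so $Y:=g(X)$ satisfies (1).
\end{proof}

\section{Residues of relations}\label{residues}

Throughout this section, $x\in\MM^e$ is generic, $K:=\dcl(x)$, and $t\in\MM$ is greater than every element of $K$. Then $(x,t)$ is generic, and we denote the derivations of $H:=\dcl(x,t)$ by $\partial_1,\dots,\partial_e,\partial_t$. We show that letting $t$ tend to $+\infty$ takes elements of split fields over $(x,t)$ to elements of split fields over $x$.

The field $K$ is an elementary substructure of $\MM$, and $H$ is the field of germs at $+\infty$ of the unary functions definable in it. Each $f\in H$ has a limit in $K\cup\{\pm\infty\}$. Those with a finite limit $\bar f$ form a valuation ring $\OO$, with maximal ideal $\mm=\{f:\bar f=0\}$. We put
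\[
\I:=\{u\in H:\ |u|\le|\partial_tf|\text{ for some }f\in\OO\}.
\]
This is an $\OO$-submodule of $H$, because $|\partial_tf|+|\partial_tg|=\partial_t(\pm f\pm g)$ for suitable signs and $\partial_t$ is $K$-linear.

\begin{lemma}\label{calculus}
Let $f\in\OO$.
\begin{enumerate}
\item For $1\le i\le e$, we have $\partial_if\in\OO$ and $\overline{\partial_if}=\partial_i\bar f$.
\item If $u\in H\setminus\I$, then $(\partial_tf)/u\in\mm$.
\item If $0\ne g\in H$ and $(\partial_tg)/g\in\I$, then $g$ is a unit of $\OO$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Subtracting $\bar f$, we may assume that $\bar f=0$. Suppose that $\partial_if\notin\mm$, say $\partial_if>\kappa(x)>0$ with $\kappa$ a $\PP$-definable function. Regard $f$ as a $\PP$-definable function on $\RR^{e+1}$. There is a $\PP$-definable $T$ such that the following holds for $z=x$: we have $f(z,s)\to0$ as $s\to+\infty$, and for $s>T(z)$ the function $f$ is $C^1$ near $(z,s)$ with $\partial_if(z,s)>\kappa(z)>0$.

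This then holds for all $z$ in a real open cell on which $\kappa$ and $T$ are continuous. Take a compact segment in this cell parallel to the $i$-th axis. For large $s$, the values of $f(\cdot,s)$ at its endpoints differ by at least a positive constant, although both tend to $0$. This is a contradiction.

(2) Otherwise $u\in\OO\,\partial_tf\subseteq\I$.

(3) The derivative of $\log|g|$ is eventually bounded in absolute value by that of a monotone function with a finite limit. So $\log|g|\in\OO$.
\end{proof}

Let $F$ be a field over $(x,t)$. Put $\OO_F:=\OO\cap F$ and $\bar F:=\{\bar f:f\in\OO_F\}$, and let $A_F$ be the subring of $\bigwedge\Omega_F$ generated by all $f$ and $df$ with $f\in\OO_F$.

\begin{lemma}\label{residue}
$\bar F$ is a field over $x$. The map $f\mapsto\bar f$ extends to a graded ring homomorphism $A_F\to\bigwedge\Omega_{\bar F}$, written $\eta\mapsto\bar\eta$, that commutes with $d$ and sends relations to relations.
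\end{lemma}

\begin{proof}
If $c\in\OO_F^n$ lies in $S^*$, with $S$ definable, then $\bar c\in(\cl S)^*$. So $c$ is free whenever $\bar c$ is, and there is a longest tuple $c$ in $\OO_F$ with $\bar c$ free. Maximality gives $\bar F\subseteq\gen{\bar c}$. Conversely, a definable function $\phi$ is continuous around $\bar c$, so $\phi(\bar c)=\overline{\phi(c)}\in\bar F$. As $\bar x=x$, it follows that $\bar F$ is a field over $x$.

The elements of $A_F$ are the forms $\theta[c]$ obtained by substituting an arbitrary tuple $c\in\OO_F^n$ into a differential form $\theta$ on $\RR^n$ with polynomial coefficients. We want to put $\overline{\theta[c]}:=\theta[\bar c]$. For this, it suffices to check that $\theta[c]=0$ implies $\theta[\bar c]=0$.

Some subtuple of $c$ is a basis of $\gen c$, and the other entries are definable functions of it. Since $\theta[c]=0$, the graph of these functions over a suitable open cell is a definable manifold $S\subseteq\RR^n$ such that $c\in S^*$ and $\theta$ pulls back to zero on $S$. Take a definable Whitney stratification of $\cl S$ compatible with $S$. Then $\theta$ pulls back to zero on the strata contained in $S$.

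By Whitney's condition (a), each tangent space of any other stratum is contained in a limit of tangent spaces of a stratum in $S$. So $\theta$ pulls back to zero on every stratum. The point $\bar c$ lies in the extension of one of them. If we write $\bar c$ as a definable function of a basis of $\bar F$, this function takes values in that stratum around the basis. Hence $\theta[\bar c]=0$.

Finally, Lemma \ref{calculus}(1) gives $\bar\eta(\partial_i)=\overline{\eta(\partial_i)}$ for every $1$-form $\eta\in A_F$ and $1\le i\le e$.
\end{proof}

For the next three statements, we assume that $F$ is split over $(x,t)$, and we fix a basis $\omega_1,\dots,\omega_k$ of its space of relations consisting of integrable forms. For $J\subseteq\{1,\dots,k\}$, put
\[
N_J:=\bigoplus_{j\in J}F\omega_j,\qquad \bar N_J:=\{\bar\eta:\ \eta\in N_J\cap A_F\}.
\]
Each $\bar N_J$ is an $\bar F$-vector space of relations.

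\begin{lemma}\label{lattice}
\begin{enumerate}
\item For $j\in J$, the space $\bar N_{J\setminus\{j\}}$ has codimension at most $1$ in $\bar N_J$.
\item If $\dim\bar N_J\le1$, then every element of $\bar N_J$ is integrable.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\eta,\zeta\in N_J\cap A_F$. Some nontrivial combination $\lambda\eta+\mu\zeta$ lies in $N_{J\setminus\{j\}}$. Since $\OO_F$ is a valuation ring, we can arrange that $\lambda,\mu\in\OO_F$ and that one of them is $1$. So $\bar\eta$ and $\bar\zeta$ are dependent modulo $\bar N_{J\setminus\{j\}}$.

(2) Let $\eta=\sum f_l\,dg_l\in N_J$, with $f_l,g_l\in\OO_F$. Let $\Lambda\subseteq A_F$ be the $\OO_F$-module generated by the $df_l$, the $dg_l$ and finitely many further differentials of elements of $\OO_F$, chosen so that $\Lambda$ spans $\Omega_F$. Finitely generated torsion-free modules over a valuation ring are free. Applying this to $\Lambda/(\Lambda\cap N_J)$, and then to the direct summand $\Lambda\cap N_J$, we find a basis $\theta_1,\dots,\theta_m$ of $\Lambda$ whose first $r:=|J|$ members form an $F$-basis of $N_J$. Thus
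\[
d\eta=\sum_l df_l\wedge dg_l=\sum_{p<q}c_{pq}\,\theta_p\wedge\theta_q\quad\text{with }c_{pq}\in\OO_F.
\]
Since $N_J$ is spanned by integrable forms, $d\eta\in N_J\wedge\Omega_F$. Hence $c_{pq}=0$ for $p>r$. Taking residues gives $d\bar\eta\in\bar N_J\wedge\Omega_{\bar F}$, and therefore $\bar\eta\wedge d\bar\eta=0$.
\end{proof}

We now differentiate in the direction of $t$. By Remark \ref{splitrmk}, the map $\eta\mapsto\eta(\partial_t)$ is a linear form on $\Omega_F$ with values in $F$. Let $\nabla\eta$ be the contraction of $d\eta$ with it, so that
\begin{equation}\label{nabla}
\nabla(f\,dg)=(\partial_tf)\,dg-(\partial_tg)\,df.
\end{equation}
If $\omega$ is a relation and $\lambda\in F$, then $\nabla(\lambda\omega)=(\partial_t\lambda)\omega+\lambda\nabla\omega$. If $\omega$ is moreover nonzero and integrable, then $d\omega=\beta\wedge\omega$ for some $\beta\in\Omega_F$. Hence there is $\rho(\omega)\in F$, namely $\beta(\partial_t)$, such that
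\begin{equation}\label{rho}
\nabla\omega=\rho(\omega)\,\omega,\qquad\rho(\lambda\omega)=\rho(\omega)+\frac{\partial_t\lambda}{\lambda}\quad(\lambda\ne0).
\end{equation}
For a relation $\eta$, we write $\eta_j$ for its component in $F\omega_j$. We call $\eta$ \textbf{steady} if $\eta\in A_F$ and $\rho(\eta_j)\in\I$ whenever $\eta_j\ne0$. The components themselves need not belong to $A_F$.

\begin{lemma}\label{steady}
Every element of $\bar N_J$ is the residue of a steady element of $N_J$.
\end{lemma}

\begin{proof}
Among the elements of $N_J\cap A_F$ with the given residue, choose $\eta$ with the fewest nonzero components. Suppose that $\eta_j\ne0$ and $u:=\rho(\eta_j)\notin\I$. By \eqref{nabla} and Lemma \ref{calculus}(2), the form $u^{-1}\nabla\eta$ belongs to $A_F$ and has residue zero. So
\[
\eta-u^{-1}\nabla\eta=\sum_{\eta_l\ne0}\Big(1-\frac{\rho(\eta_l)}{u}\Big)\eta_l
\]
belongs to $N_J\cap A_F$ and has the same residue as $\eta$. It has fewer nonzero components, which is a contradiction.
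\end{proof}

\begin{prop}\label{key}
Each $\bar N_J$ is spanned by integrable forms.
\end{prop}

\begin{proof}
We use induction on $|J|$. By Lemma \ref{lattice}(2), we may assume that $\dim\bar N_J\ge2$. Let $E$ be the span of the integrable elements of $\bar N_J$. By induction, $E$ contains $\bar N_{J'}$ for every proper subset $J'$ of $J$.

Pick $j_0\in J$. By Lemma \ref{lattice}(1), the space $\bar N_{J\setminus\{j_0\}}$ is not zero. By Lemma \ref{steady}, there is a nonzero steady $\zeta\in N_{J\setminus\{j_0\}}$, and $\bar\zeta\in E$. Fix $j$ with $\zeta_j\ne0$.

Let $\eta\in N_J$ be steady, and write $\eta_j=\lambda\zeta_j$. If $\lambda\ne0$, then \eqref{rho} gives
\[
\frac{\partial_t\lambda}{\lambda}=\rho(\eta_j)-\rho(\zeta_j)\in\I.
\]
So $\lambda\in\OO_F$ in every case, by Lemma \ref{calculus}(3). Therefore $\eta-\lambda\zeta$ belongs to $N_{J\setminus\{j\}}\cap A_F$, and $\bar\eta-\bar\lambda\bar\zeta\in E$. Hence $\bar\eta\in E$, and Lemma \ref{steady} gives $E=\bar N_J$.
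\end{proof}

To apply this to $b\in\OO_F$, we need a relation in $A_F$ that involves $db$. The obvious candidate $db-(\partial_tb)\,dt-\sum(\partial_ib)\,dx_i$ may fail to lie in $A_F$ when $b$ converges slowly. The next lemma provides a better parameter than $t$.

\begin{lemma}\label{gauge}
Let $F$ be split over $(x,t)$ and $b\in\OO_F$. There are a split field $F'\supseteq F$ over $(x,t)$ and elements $\epsilon\in\mm\cap F'$ and $\lambda\in\OO_{F'}$ such that $\partial_tb=\lambda\,\partial_t\epsilon$.
\end{lemma}

\begin{proof}
We may assume that $\gamma:=\partial_tb\ne0$. Put $w_i:=(\partial_i\gamma)/\gamma\in F$ for $1\le i\le e$.

\smallskip\noindent\textbf{Case 1: some $w_i$ is not in $\OO$.} Take $F':=F$ and $\epsilon:=1/w_i$. The element $\delta:=b-\bar b$ of $\mm$ is nonzero, so $\gamma/\delta\notin\I$ by Lemma \ref{calculus}(3). Moreover, $w_i\gamma=\partial_t(\partial_ib)$, and $\partial_ib\in\OO$ by Lemma \ref{calculus}(1). Lemma \ref{calculus}(2) now gives
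\[
\frac\delta\epsilon=\frac{w_i\gamma}{\gamma/\delta}\in\mm.
\]
The germ $\lambda:=\gamma/\partial_t\epsilon$ has a limit in $K\cup\{\pm\infty\}$, which must be $0$ by l'H\^opital's rule.

\smallskip\noindent\textbf{Case 2: all $w_i$ are in $\OO$.} Write $b=f(x,t)$ with $f$ a $\PP$-definable function. By Proposition \ref{dictionary}, there is a subpfaffian set $Z$ of dimension at most $e+1$ with $(x,t,b)\in Z^*$. For suitable $\PP$-definable functions $\kappa$ and $T$, the following hold for $z=x$:
\begin{itemize}
\item $\dim Z_z\le1$, and $f(z,\cdot)$ has a finite limit at $+\infty$;
\item for $s>T(z)$, we have $(z,s,f(z,s))\in Z$, the function $f$ is $C^2$ near $(z,s)$, and at this point $\partial_tf\ne0$ and $|\partial_i\partial_tf|\le\kappa(z)|\partial_tf|$ for all $i$.
\end{itemize}
So they hold on an open cell $D\subseteq\RR^e$ around $x$ on which $\kappa$ and $T$ are continuous.

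Fix a real point $z_0\in D$. Any $z\in D$ is joined to $z_0$ by a polygonal path in $D$, along which $\kappa$ and $T$ are bounded. Integrating the differential of $\log|\partial_tf(\cdot,s)|$ along this path shows that $\partial_tf(z,s)/\partial_tf(z_0,s)$ is bounded as $s\to+\infty$. This is a first-order property of $z$, so it also holds for $z=x$.

Put $\epsilon:=f(z_0,t)-\lim_{s\to+\infty}f(z_0,s)$. We have shown that $\lambda:=\gamma/\partial_t\epsilon\in\OO$. The point $(t,\epsilon)$ lies on a real translate of $(Z_{z_0})^*$. By Proposition \ref{dictionary}, $\epsilon$ belongs to a split field $F_0$ over $t$. By Remark \ref{splitrmk}, the field $F':=\gen{F,F_0}$ is split over $(x,t)$ and contains $\lambda$.
\end{proof}

\begin{prop}\label{limitsplit}
Let $F$ be split over $(x,t)$ and $b\in\OO_F^r$. Then $\bar b$ lies in a split field over $x$.
\end{prop}

\begin{proof}
By Remark \ref{splitrmk}, we may assume that $r=1$. Enlarging $F$, we may also assume that it contains $\epsilon$ and $\lambda$ as in Lemma \ref{gauge}. Then
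\[
\eta:=db-\lambda\,d\epsilon-\sum_{i=1}^e(\partial_ib-\lambda\,\partial_i\epsilon)\,dx_i
\]
is a relation. By Lemma \ref{calculus}(1), it belongs to $A_F$ and has residue $d\bar b-\sum(\partial_i\bar b)\,dx_i$. By Proposition \ref{key}, this residue is a linear combination of integrable relations of $\bar F$. So $\bar b$ satisfies condition (3) of Proposition \ref{dictionary}.
\end{proof}

\section{Rewriting limits of subpfaffian sets}\label{limits}

We return to subsets of $\RR^n$. For $Y\subseteq\RR^{n+1}$, let $Y_\infty\subseteq\RR^n$ be the set of all limits of sequences $(y_\nu)$ such that $(y_\nu,s_\nu)\in Y$ for some $s_\nu\to+\infty$. If $Y$ is nonempty and $\PP$-definable, then $Y_\infty$ is closed and $\PP$-definable. Moreover $\dim Y_\infty<\dim Y$, as one sees by substituting $1/s$ for $s$ and taking the frontier.

\begin{lemma}\label{frontierlimit}
For every subpfaffian set $Z\subseteq\RR^n$ there is a subpfaffian set $W\subseteq\RR^{n+1}$ with $\dim W\le\dim Z$ and $\fr Z\subseteq W_\infty$.
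\end{lemma}

\begin{proof}
Write $Z=\bigcup g_i(X_i)$ as in Corollary \ref{charts}, and put
\[
W:=\bigcup_i\{(g_i(a),\|a\|^2):a\in X_i\}.
\]
A point of $\fr Z$ is the limit of a sequence $g_i(a_\nu)$ with $a_\nu\in X_i$. Since $X_i$ is closed and $g_i$ is continuous, we must have $\|a_\nu\|\to\infty$.
\end{proof}

\begin{prop}\label{limitcover}
If $Y\subseteq\RR^{n+1}$ is subpfaffian, then $Y_\infty$ is contained in a subpfaffian set of the same dimension as $Y_\infty$.
\end{prop}

\begin{proof}
We use induction on $\dim Y_\infty$, starting with the empty set. Stratify $Y_\infty$ into $\PP$-definable cells. It is the union of the closures of the strata that are open in it, so it suffices to cover $\cl C$ for one such stratum $C$. Put $e:=\dim C$. After a permutation of the first $n$ coordinates, $C$ is the graph of a continuous map $\beta:D\to\RR^{n-e}$, where $D\subseteq\RR^e$ is an open cell. We write the points of $\RR^{n+1}$ as $(z,y,s)$ with $z\in\RR^e$ and $y\in\RR^{n-e}$.

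\smallskip\noindent\textbf{Claim.} For every generic $x\in D^*$, there is a subpfaffian set $Z$ of dimension at most $e$ with $(x,\beta(x))\in Z^*$.
\smallskip

Grant the claim. By saturation, finitely many such sets cover the graph of $\beta$ over the complement in $D$ of a $\PP$-definable set of dimension less than $e$. Their union $Z$ is subpfaffian, has dimension at most $e$, and contains a dense subset of $C$. With $W$ as in Lemma \ref{frontierlimit}, we get $\cl C\subseteq Z\cup W_\infty$ and $\dim W_\infty<e$. The inductive hypothesis, applied to $W$, finishes the proof.

To prove the claim, we first note that
\begin{equation}\label{fiberwise}
\beta(z)\in(Y_z)_\infty
\end{equation}
holds around $x$. If not, there would be a positive continuous function $r$ on a nonempty open subset $D'$ of $D$ such that $Y$ misses
\[
\{(z,y,s):\ z\in D',\ \|y-\beta(z)\|<r(z),\ s>1/r(z)\}.
\]
This is impossible because $C\subseteq Y_\infty$.

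Next, apply Lemma \ref{cutting} to $Y$ and the projection $(z,y,s)\mapsto(z,s)$. We obtain a subpfaffian set $Y'\subseteq Y$ whose fibers $Y'_{z,s}$ are finite and meet every component of $Y_{z,s}$. In particular, $\dim Y'\le e+1$.

Let $z\in D$ satisfy \eqref{fiberwise}; we show that $\beta(z)\in(Y'_z)_\infty$. Since $C$ is open in $Y_\infty$, some closed ball $Q$ centered at $\beta(z)$ meets $(Y_z)_\infty$ only at its center. By compactness, $Y_{z,s}$ misses the boundary of $Q$ for large $s$. Take $s_\nu\to+\infty$ and $y_\nu\in Y_{z,s_\nu}$ with $y_\nu\to\beta(z)$. For large $\nu$, the component of $y_\nu$ in $Y_{z,s_\nu}$ lies in $Q$, and it contains a point $y'_\nu$ of $Y'_{z,s_\nu}$. All accumulation points of $(y'_\nu)$ lie in $Q\cap(Y_z)_\infty$, so $y'_\nu\to\beta(z)$.

This conclusion transfers to $z=x$. For large $s$, the fiber of $(Y')^*$ over $x$ is a finite union of graphs of maps in the variable $s$, each $\PP$-definable over $x$. One of these maps must tend to $\beta(x)$. Let $b$ be its value at some $t>\dcl(x)$. Then $(x,b,t)\in(Y')^*$, so $b$ lies in a split field over $(x,t)$ by Proposition \ref{dictionary}. Since $\bar b=\beta(x)$, the claim follows from Propositions \ref{limitsplit} and \ref{dictionary}.
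\end{proof}

\begin{proof}[Proof of Theorem 1]
Take $W$ as in Lemma \ref{frontierlimit}. Then $\dim W_\infty<\dim Z$, and Proposition \ref{limitcover} applies to $W$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
We show by induction on $n$ that the subpfaffian subsets of $\RR^n$ are closed under complements. This is clear for $n=0$. Assume it for $n$, and let $Y\subseteq\RR^{n+1}$ be subpfaffian.

By Corollary \ref{charts}, $Y$ is a finite union of subpfaffian sets $Y_i$, each of which is open or has dimension at most $n$. The set $\bd Y_i$ equals $\fr Y_i$ in the first case and $Y_i\cup\fr Y_i$ in the second. By Theorem 1, $\bd Y$ is therefore contained in a subpfaffian set $Z$ of dimension at most $n$.

By the good directions lemma \cite[Chapter 7, Section 4]{vdD}, applied in $\PP$, there is a direction such that every line in that direction meets $Z$ in a finite set. After a linear change of coordinates, all fibers $Z_z$ with $z\in\RR^n$ are finite, and their cardinalities are bounded.

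The sets $\{z:|Z_z|\ge j\}$ are subpfaffian, so by induction the sets $C_j:=\{z:|Z_z|=j\}$ are too. Consider the sets
\[
\{(z,y):\ z\in C_j\text{ and there are }y_1<\dots<y_j\text{ in }Z_z\text{ such that }\Phi\},
\]
where $\Phi$ is one of the conditions $y=y_l$ or $y_l<y<y_{l+1}$, with $y_0:=-\infty$ and $y_{j+1}:=+\infty$. The nonempty ones form a finite partition of $\RR^{n+1}$ into subpfaffian sets $P$. Each nonempty fiber $P_z$ is a point or an interval disjoint from $(\bd Y)_z$. So it is contained in $Y_z$ or disjoint from it, and
\[
P\setminus Y=P\cap\Pi_n^{-1}\big(\RR^n\setminus\Pi_n(P\cap Y)\big).
\]
This set is subpfaffian by induction. Hence so is $\RR^{n+1}\setminus Y$.

The subpfaffian sets are thus closed under boolean operations, products and projections. They include the definable sets and the Rolle hypersurfaces, so they are exactly the sets definable in $\R_1$.
\end{proof}

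\section{Conclusion}\label{conclusion}

It remains to derive the two corollaries. For the first, we use the following facts from Khovanskii theory, proved for arbitrary $\R$ in \cite[Corollaries 3.3(1) and 3.4, Proposition 3.6]{LS}.
\begin{itemize}
\item[(N1)] Nested subpfaffian sets are $\PP$-definable, and they are closed under finite unions, intersections and products.
\item[(N2)] Let $V$ be a nested Rolle leaf of $(d_0,\dots,d_k)$ on $M$. Let $N\subseteq M$ be a definable $C^2$-cell on which each $TN\cap d_i$ has constant dimension. Then $N\cap V$ is a finite union of nested Rolle leaves of the sequence formed by the distinct distributions $TN\cap d_i$.
\end{itemize}
The way we turn a leaf over $\R_j$ into nested leaves over $\R$ is adapted from \cite[Section 11]{LS}.

\begin{proof}[Proof of Corollary 1]
We show by induction on $j$ that every set definable in $\R_j$ is nested subpfaffian over $\R$. For $j=0$, use the leaf $V_0=\RR^n$. Assume the statement for $j$. By (N1) and the Main Theorem for $\R_j$, it suffices to treat a Rolle leaf $L\subseteq\RR^n$ of a form $\omega=\sum a_i\,dx_i$ definable in $\R_j$.

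The graph of $(a_1,\dots,a_n)$ is a finite union of sets $\Pi_{2n}(A\cap V)$, with $A$ definable and $V$ a nested Rolle leaf of some $(d_0,\dots,d_k)$ on a manifold $M$. Write $(x,y)$ for the first $2n$ coordinates and put $\theta:=\sum y_i\,dx_i$. As in the proof of Lemma \ref{cutting}, partition $A\cap M$ into definable $C^2$-cells $N$ on which each $TN\cap d_i$, as well as $TN\cap d_k\cap\ker\theta$, has constant dimension.

By (N2), we may assume that $M=A=N$; then $V$ is connected. The restriction $f$ of $\Pi_n$ to $V$ satisfies $f^*\omega=\theta|_V$. If $\theta$ vanishes on $d_k$, then $f^{-1}(L)$ is empty or equal to $V$, by Lemma \ref{pullback}(1). Otherwise, $d_{k+1}:=d_k\cap\ker\theta$ is a definable $C^1$-distribution of codimension $1$ in $d_k$. By Lemma \ref{pullback}(2), the set $f^{-1}(L)$ is then a finite union of nested Rolle leaves of $(d_0,\dots,d_{k+1})$. Since $L$ is the union of the projections of the finitely many sets $f^{-1}(L)$, it is nested subpfaffian.
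\end{proof}

For the second corollary, fix $x\in\MM\setminus\RR$. Let $\partial$ be the derivation of $\dcl(x)$; its field of constants is $\RR$. Let $K_j$ be the set of values at $x$ of the functions definable in $\R_j$. By Example 1, each element of $K_j$ has a primitive in $K_{j+1}$. Since $\PP(\R_j)=\PP$, Section \ref{fields} applies with any $\R_j$ in place of $\R$ and with the same $\MM$. On a split field over $x$, we define $\nabla$ by \eqref{nabla} with $\partial$ in place of $\partial_t$; then \eqref{rho} still holds.

\begin{prop}\label{iterated}
Let $u_1,\dots,u_n\in K_1$ satisfy $\partial u_a\in K_0$ for all $a$, and assume that $(x,u_1,\dots,u_n)$ is free with respect to $\R$. For $a<b$, let $w_{ab}\in K_2$ be a primitive of $u_b\,\partial u_a$. Then $\big(x,(w_{ab})_{a<b}\big)$ is free with respect to $\R_1$.
\end{prop}

\begin{proof}
Suppose not. We first apply Ostrowski's argument over $\R_1$, in the field generated by $x$ and the $w_{ab}$. The relations $\xi_{ab}:=dw_{ab}-(\partial w_{ab})\,dx$ are closed, because $\partial w_{ab}\in K_1$. So this field is split, and by assumption the $\xi_{ab}$ are linearly dependent.

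Take a shortest dependence $\sum c_{ab}\xi_{ab}=0$ in which some coefficient is $1$. Applying $\nabla$ gives $\sum(\partial c_{ab})\xi_{ab}=0$, so all $c_{ab}$ are real. The differential of $w:=\sum c_{ab}w_{ab}$ is then a multiple of $dx$, and hence $w\in K_1$.

From now on we work over $\R$. The point $(x,u_1,\dots,u_n,w)$ lies on a curve definable in $\R_1$. By the Main Theorem and Proposition \ref{dictionary}, its entries lie in a split field $F$ over $x$. Consider the relations
\[
\theta_a:=du_a-(\partial u_a)\,dx,\qquad
\theta:=dw-\sum_{a<b}c_{ab}\big(u_b(\partial u_a)\,dx+u_a\theta_b\big).
\]
The $\theta_a$ are linearly independent, and since $\partial u_a\in\gen x$ we have
\begin{equation}\label{structure}
d\theta_a=0,\qquad d\theta=-\sum_{a<b}c_{ab}\,\theta_a\wedge\theta_b.
\end{equation}
In particular, $\nabla$ annihilates $\theta$ and each $\theta_a$.

Let $\omega_1,\dots,\omega_k$ be a basis of the relations of $F$ consisting of integrable forms. By \eqref{rho}, $\nabla$ preserves each line $F\omega_p$, and its kernel on that line has dimension at most $1$ over $\RR$. After rescaling the $\omega_p$, we may therefore assume that $\theta$ and all $\theta_a$ are \emph{real} linear combinations of them. Write $\theta_a=\sum_pv_{pa}\omega_p$. The vectors $v_p:=(v_{p1},\dots,v_{pn})$ span $\RR^n$.

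Let $e_1,\dots,e_k$ be the first $k$ members of the basis dual to $(\omega_1,\dots,\omega_k,dx)$, and let $p\ne q$. Since $d\omega_l$ is divisible by $\omega_l$, we have $d\omega_l(e_p,e_q)=0$ for $l\notin\{p,q\}$. The equations $d\theta_a=0$ thus give
\[
d\omega_p(e_p,e_q)\,v_p+d\omega_q(e_p,e_q)\,v_q=0.
\]
If $v_p$ and $v_q$ are independent, it follows that every $d\omega_l$ vanishes on $(e_p,e_q)$, and hence so does $d\theta$. By \eqref{structure}, the alternating form
\[
\sigma(v,v'):=\sum_{a<b}c_{ab}(v_av'_b-v_bv'_a)
\]
then vanishes on $(v_p,v_q)$. It also does so if $v_p$ and $v_q$ are dependent. So $\sigma=0$, although some $c_{ab}$ equals $1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary 2]
Let $J\subseteq(0,1)$ be a nonempty open interval and $x\in J^*\setminus\RR$. The functions $\log x$, $-\log(1-x)$ and $\log(1+x)$ are algebraically independent over $\RR(x)$ by \cite{Ost}, since no nontrivial real linear combination of them is algebraic. So for $j=0$, there are $u_1,u_2,u_3\in K_{j+1}$ with derivatives in $K_j$ such that $(x,u_1,u_2,u_3)$ is free with respect to $\R_j$.

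Given such a triple for $j$, Proposition \ref{iterated} applied to $\R_j$ shows that $(w_{12},w_{13},w_{23})$ is such a triple for $j+1$. Hence $K_j\ne K_{j+1}$ for all $j$. In the first step we can take for $w_{12}$ the dilogarithm $-\int_0^x\log(1-s)\,ds/s$, whose restriction to $J$ is therefore not definable in $\R_1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ax} J. Ax, \emph{On Schanuel's conjectures}, Ann. of Math. (2) \textbf{93} (1971), 252--268.

\bibitem{CLM} F. Cano, J.-M. Lion and R. Moussu, \emph{Fronti\`ere d'une hypersurface pfaffienne}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{28} (1995), 591--646.

\bibitem{vdD} L. van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge University Press, 1998.

\bibitem{DL} L. van den Dries and A. Lewenberg, \emph{$T$-convexity and tame extensions}, J. Symbolic Logic \textbf{60} (1995), 74--102.

\bibitem{DM} L. van den Dries and C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. \textbf{84} (1996), 497--540.

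\bibitem{FK} A. Fornasiero and E. Kaplan, \emph{Generic derivations on o-minimal structures}, J. Math. Log. \textbf{21} (2021).

\bibitem{FJN} J. Freitag, L. Jimenez and J. Nagloo, \emph{Special classes of functions}, arXiv:2604.26187.

\bibitem{Gab} A. Gabrielov, \emph{Complements of subanalytic sets and existential formulas for analytic functions}, Invent. Math. \textbf{125} (1996), 1--12.

\bibitem{Kho} A. Khovanskii, \emph{Fewnomials}, Transl. Math. Monogr. 88, Amer. Math. Soc., 1991.

\bibitem{LR} J.-M. Lion and J.-P. Rolin, \emph{Volumes, feuilles de Rolle de feuilletages analytiques et th\'eor\`eme de Wilkie}, Ann. Fac. Sci. Toulouse Math. (6) \textbf{7} (1998), 93--112.

\bibitem{LSH} J.-M. Lion and P. Speissegger, \emph{Un th\'eor\`eme de type Haefliger d\'efinissable}, Ast\'erisque \textbf{323} (2009), 197--221.

\bibitem{LS} J.-M. Lion and P. Speissegger, \emph{The theorem of the complement for nested subpfaffian sets}, Duke Math. J. \textbf{155} (2010), 35--90; arXiv:math/0602196.

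\bibitem{MR} R. Moussu and C. Roche, \emph{Th\'eor\`emes de finitude pour les vari\'et\'es pfaffiennes}, Ann. Inst. Fourier \textbf{42} (1992), 393--420.

\bibitem{Ost} A. Ostrowski, \emph{Sur les relations alg\'ebriques entre les int\'egrales ind\'efinies}, Acta Math. \textbf{78} (1946), 315--318.

\bibitem{Spe} P. Speissegger, \emph{The Pfaffian closure of an o-minimal structure}, J. Reine Angew. Math. \textbf{508} (1999), 189--211.

\bibitem{Notes} P. Speissegger, \emph{Pfaffian closure}, online notes, \texttt{math.mcmaster.ca/\textasciitilde speisseg/blog/?p=1817}.

\bibitem{Vor} N. Vorobjov, \emph{An exponential {\L}ojasiewicz inequality for semi-Pfaffian sets}, arXiv:2609.20361.

\bibitem{Wil96} A. J. Wilkie, \emph{Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function}, J. Amer. Math. Soc. \textbf{9} (1996), 1051--1094.

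\bibitem{Wil99} A. J. Wilkie, \emph{A theorem of the complement and some new o-minimal structures}, Selecta Math. (N.S.) \textbf{5} (1999), 397--421.

\end{thebibliography}

\end{document}
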